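# Strict $\mathbb A^1$-invariance and the Hurewicz theorem over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over any field, every strongly $\mathbb A^1$-invariant sheaf of abelian groups is strictly $\mathbb A^1$-invariant. Morel proved this for perfect fields. Our proof uses neither transfers nor the Rost–Schmid complex. We also prove that every $\mathbb A^1$-invariant quotient of a strongly $\mathbb A^1$-invariant sheaf of groups is strongly $\mathbb A^1$-invariant. It follows that the Hurewicz map $\pi_1^{\mathbb A^1}\to H_1^{\mathbb A^1}$ of an $\mathbb A^1$-connected space is always surjective. Contrary to expectation, it need not be the abelianization: over every field, a smooth projective rational threefold gives a counterexample. Finally, both invariance theorems fail over every Dedekind scheme of dimension one.

## 1. Introduction

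Let $k$ be a field and $\mathrm{Sm}_k$ the category of smooth separated $k$-schemes of finite type, with the Nisnevich topology. A sheaf of groups $G$ is *strongly $\mathbb A^1$-invariant* if $H^i(U,G)\to H^i(\mathbb A^1\times U,G)$ is bijective for $i=0,1$ and all $U$. An abelian sheaf is *strictly $\mathbb A^1$-invariant* if this holds for all $i$. We shorten these terms to *strongly invariant* and *strictly invariant*.

### Previous results

**Imperfect fields.** Unstable motivic homotopy theory rests on Morel's theorem that strongly invariant abelian sheaves over a *perfect* field are strictly invariant [Mo12, Theorem 5.46]. Bachmann [Ba] gives a complete account. The imperfect case has remained open; see [CH, Remark 1.4].

There are strict invariance theorems over imperfect fields for sheaves *with transfers*. Suslin [Su] and Garkusha [Ga] invert the characteristic, and Druzhinin [Dr1] works integrally. General homotopy sheaves do not have transfers.

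**Quotients and surjectivity.** Choudhury and Hogadi [CH] stated that, over a perfect field, $\mathbb A^1$-invariant quotients of strongly invariant sheaves of groups are strongly invariant. They deduced that $\pi_1^{\mathbb A^1}\to H_1^{\mathbb A^1}$ is surjective.

Asok, Bachmann and Hopkins pointed out a gap in the proof [ABH, Remark 3]. They proved the quotient statement for $\mathbb A^1$-solvable and for locally nilpotent sheaves over perfect fields [ABH, Proposition 2.11], and left the general case open. A case with abelian kernel is treated in [BHS]. Surjectivity of the Hurewicz map still appears as a hypothesis in [GW].

**Abelianization.** The Hurewicz map was expected to identify $H_1^{\mathbb A^1}$ with the abelianization of the sheaf $\pi_1^{\mathbb A^1}$ ([Mo12, 6.36], [CH, §1]). The case of $\mathbb P^1$ is [CH, Proposition 4.1].

### New results

We settle all three problems. In Theorems A–D the field $k$ is arbitrary.

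**Theorem A.** *Every strongly $\mathbb A^1$-invariant sheaf of abelian groups on $\mathrm{Sm}_k$ is strictly $\mathbb A^1$-invariant.*

**Theorem B.** *Let $G\to Q$ be an epimorphism of sheaves of groups on $\mathrm{Sm}_k$. If $G$ is strongly $\mathbb A^1$-invariant and $Q$ is $\mathbb A^1$-invariant, then $Q$ is strongly $\mathbb A^1$-invariant.*

**Theorem C.** *Let $\mathcal X$ be a pointed connected motivic space over $k$.*

1. *The sheaves $\pi_n^{\mathbb A^1}(\mathcal X)$ for $n\ge2$ are strictly invariant, and the Postnikov truncations of $\mathcal X$ are motivic spaces.*
2. *If $\mathcal X$ is $(n-1)$-connected with $n\ge 2$, then $\pi_n^{\mathbb A^1}(\mathcal X)\to H_n^{\mathbb A^1}(\mathcal X)$ is an isomorphism.*
3. *The map $\pi_1^{\mathbb A^1}(\mathcal X)\to H_1^{\mathbb A^1}(\mathcal X)$ is an epimorphism. It identifies $H_1^{\mathbb A^1}(\mathcal X)$ with the largest $\mathbb A^1$-invariant quotient of $\pi_1^{\mathbb A^1}(\mathcal X)^{\rm ab}$.*

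Over perfect fields, parts 1 and 2 are due to Morel.

For the next theorem, fix an elliptic curve $E\subset\mathbb P^2$ over the prime field of $k$. In positive characteristic, take it to be ordinary.

**Theorem D.** *Let $X$ be the blow-up of $\mathbb P^2_k\times\mathbb P^1_k$ along $E\times\{0,\infty\}$. Then $X$ is $\mathbb A^1$-connected, and $\pi_1^{\mathbb A^1}(X)^{\rm ab}$ is not $\mathbb A^1$-invariant. In particular,*
$$\pi_1^{\mathbb A^1}(X)^{\rm ab}\longrightarrow H_1^{\mathbb A^1}(X)$$
*is not injective.*

Theorems A and B do not extend to one-dimensional bases, such as $\operatorname{Spec}\mathbb Z$.

**Theorem E.** *Let $S$ be a connected Dedekind scheme of dimension one. The analogues of Theorems A and B for $\mathrm{Sm}_S$ are false. Moreover, $\mathbb A^1$-localization over $S$ does not preserve connective sheaves of spectra.*

Morel conjectured that connective spectra are preserved over every regular base [Mo05, Conjecture 2]. Ayoub [Ay] disproved this using a singular surface. Over Dedekind schemes, connectivity drops by at most one [SS, Dr2]. Theorem E shows that the drop occurs.

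### Method

Morel needs perfectness to make closed subsets generically smooth, so that homotopy purity applies. We avoid purity. After a change of ground field, every henselian local scheme of positive dimension lies over a closed point $x\in\mathbb A^1$, and we use only the divisor over $x$. This divisor need not be smooth. Its local cohomology can nevertheless be computed from the smooth schemes $(\mathbb A^1\setminus x)\times U$.

The induction on cohomological degree follows the pattern of Voevodsky's proof for sheaves with transfers [MVW, Lecture 24]. In place of transfers we use Gabber's effacement argument [CHK], relative to a curve. Relative presentation lemmas of this kind appear in [SS, Dr2], and vanishing on generic fibres of henselian schemes is used in [DKØ]. We prove the versions we need in §3.

## 2. Conventions and quoted results

Sheaves, torsors and cohomology are Nisnevich unless stated otherwise. A *motivic space* is an $\mathbb A^1$-invariant sheaf of spaces.

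A noetherian scheme is *essentially smooth* if it is a cofiltered limit of smooth $k$-schemes with affine étale transition maps. Sections, torsors and cohomology extend to such schemes by passage to the limit. Separable extension of the ground field preserves the three invariance properties. It also commutes with $\mathbb A^1$-localization and with homotopy sheaves (see [Ba, §1], [SS, §1]).

A *germ* is a scheme $Y^h_y=\operatorname{Spec}\mathcal O^h_{Y,y}$ with $Y\in\mathrm{Sm}_k$. Germs form a conservative family of points. Henselian local schemes, and in particular fields, have no higher cohomology and no nontrivial torsors. Cohomological dimension is bounded by Krull dimension.

A *neighbourhood* of a closed subscheme $D\subset Y$ is an étale map $Y'\to Y$ that is an isomorphism over $D$. We also allow cofiltered limits of these with affine transition maps. For any sheaf of spaces $\mathcal F$ we then have
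$$\mathcal F(Y)\simeq\mathcal F(Y')\times_{\mathcal F(Y'\setminus D)}\mathcal F(Y\setminus D).$$
We call this *patching*. It applies to sections and to torsors, and it gives excision for cohomology with supports.

We use the following facts, all valid over any field.

* **(F1)** A sheaf of groups $G$ is strongly invariant if and only if $BG$ is a motivic space [Ba, Lemma 1.5]. Likewise, $K(M,n)$ is a motivic space if and only if $H^i(-,M)$ is $\mathbb A^1$-invariant for $i\le n$.
* **(F2)** In a fibre sequence whose base is a connected motivic space, the fibre is a motivic space if and only if the total space is [Ba, Lemma 1.9]. Hence extensions of strongly invariant sheaves are strongly invariant. Also, a normal subsheaf $N$ of a strongly invariant $G$ is strongly invariant if and only if $G/N$ is $\mathbb A^1$-invariant [ABH, Lemma 2.7].
* **(F3)** The sheaves $\pi_n^{\mathbb A^1}$ for $n\geq1$ are strongly invariant (Morel; see [Ba, Theorem 1.6]).
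* **(F4)** The $\mathbb A^1$-localization of a connective sheaf of spectra is connective and has strictly invariant homotopy sheaves [Mo05, Theorem 6.1.8 and §6.2]. The same therefore holds for complexes of abelian sheaves.

The proofs of Theorems A and B use only (F1). Note also that a subsheaf of an $\mathbb A^1$-invariant sheaf is $\mathbb A^1$-invariant.

## 3. Local geometry

**Lemma 3.1.** *Let $z$ be a closed point of a smooth curve $C$ over a field $\kappa$. There is a function $t\in\mathcal O_{C,z}$ that is étale at $z$ as a map to $\mathbb A^1_\kappa$ and satisfies $\kappa(z)=\kappa(t(z))$.*

*Proof.* Let $t_0$ be any étale coordinate, and let $\kappa_s$ be the separable closure of $\kappa$ in $\kappa(z)$. Then $\kappa(z)$ is both separable and purely inseparable over $\kappa_s(t_0(z))$, so the two fields are equal. The primitive element theorem allows one inseparable generator, so $\kappa(z)=\kappa(\alpha)$ for some $\alpha$.

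Lift $\alpha$ to a function $t$. We need $dt\ne0$ in the line $\Omega_{C/\kappa}\otimes\kappa(z)$. If $\kappa(z)/\kappa$ is inseparable, this holds because $d\alpha\neq0$ in $\Omega_{\kappa(z)/\kappa}$. Otherwise the line is spanned by $d\varpi$ for a uniformizer $\varpi$, and one of $t$ and $t+\varpi$ works. ∎

**Lemma 3.2.** *A germ $Y_y^h$ of dimension $d$ is $k$-isomorphic to $(\mathbb A^d_F)^h_z$, where $F/k$ is finitely generated and separable and $z$ is a closed point.*

*Proof.* Choose étale coordinates $t_1,\dots,t_m$ near $y$. Order them so that $t_{d+1}(y),\dots,t_m(y)$ is a transcendence basis of $\kappa(y)/k$, and put $F_0=k(t_{d+1},\dots,t_m)$. Then $\mathcal O_{Y,y}$ is the local ring at a closed point of an étale $\mathbb A^d_{F_0}$-scheme.

Let $F$ be the separable closure of $F_0$ in $\kappa(y)$. By Hensel's lemma, $F$ lifts to $\mathcal O^h_{Y,y}$. This gives a pro-étale map $Y^h_y\to\mathbb A^d_F$. Its residue extension at $y$ is both separable and purely inseparable, hence trivial. ∎

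**Lemma 3.3.** *Let $W$ be a germ with closed point $w$. Let $z$ be a closed point of $\mathbb A^1_w$, and put $X=(\mathbb A^1_W)^h_z$. Let $f\in\mathcal O(X)$ be a non-unit that is nonzero on $X_w$. Then $D=V(f)$ is finite over $W$, the map $D\to\mathbb A^1_W$ is a closed immersion, and $X$ is a neighbourhood of $D$ in $\mathbb A^1_W$.*

*Proof.* Take an affine étale $\mathbb A^1_W$-scheme $(Y,z)$, in the system defining $X$, on which $f$ is defined. The zero scheme of $f$ in $Y$ is quasi-finite over $W$ at $z$. Since $W$ is henselian, its local scheme at $z$ is open and closed in it, and is finite over $W$ [EGA IV, 18.5.11]. This local scheme is henselian, so it equals $D$.

The ring of $D_w$ is a finite-length quotient of $\mathcal O^h_{\mathbb A^1_w,z}$, hence a quotient of $\kappa(w)[t]$. By Nakayama's lemma, $D\to\mathbb A^1_W$ is a closed immersion.

Finally, $D$ is a section of the separated étale $D$-scheme $Y\times_{\mathbb A^1_W}D$, so it is open and closed there. Deleting its complement from $Y$ gives a neighbourhood of $D$. Such neighbourhoods are cofinal in the system defining $X$. ∎

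**Lemma 3.4.** *Let $Y\to B$ be a smooth morphism in $\mathrm{Sm}_k$, let $y\in Y$ lie over $b\in B$, and put $X=Y^h_y$. Let $f\in\mathcal O(X)$ be a non-unit that is nonzero on $X_b$. Then there are a germ $W$ over $B$ and a $B$-isomorphism $X\cong(\mathbb A^1_W)^h_z$ satisfying the hypotheses of Lemma 3.3.*

*Proof.* Choose an étale $B$-map $Y\to\mathbb A^m_B$ near $y$. The domain $\mathcal O(X_b)$ is algebraic over $\kappa(b)[t_1,\dots,t_m]$. So the image of $f$ divides a nonzero polynomial $g$. This polynomial is nonconstant because $f$ is not a unit. After a substitution $t_i\mapsto t_i+t_m^{e_i}$ for $i<m$, we may assume that $g$ is monic in $t_m$ up to a scalar.

Let $w$ be the image of $y$ in $\mathbb A^{m-1}_B$, and let $W$ be the germ at $w$. On the smooth curve $Y_w$, the function $g$ has finitely many zeros, and $y$ is one of them. Hence $y$ is closed in $Y_w$ and $f$ is nonzero on $X_w$.

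Choose a coordinate on $Y_w$ by Lemma 3.1 and lift it to $Y$ near $y$. The resulting map $Y\to\mathbb A^{m-1}_B\times\mathbb A^1$ is étale at $y$ with trivial residue extension. It therefore induces an isomorphism of germs. ∎

**Proposition 3.5.** *Let $\mathcal F$ be a pointed motivic space, and let $X=Y^h_y$ be a germ with function field $K$.*

(a) *For every $T\in\mathrm{Sm}_k$, the map $\pi_0\mathcal F(T\times X)\to\pi_0\mathcal F(T_K)$ has trivial kernel.*

(b) *Suppose that $Y\to\mathbb A^1$ is smooth and sends $y$ to a closed point $x$. Then $\pi_0\mathcal F(X\setminus X_x)\to\pi_0\mathcal F(K)$ has trivial kernel.*

*Proof.* We first prove a common generalization. Take $B,f,W,D$ as in Lemmas 3.3 and 3.4. Let $B'\to B$ be smooth, and denote base change to $B'$ by a prime. We claim that a class $\alpha\in\pi_0\mathcal F(X')$ which is trivial on $X'\setminus D'$ is trivial.

Since $D'$ is finite over $W'$, it is closed in $\mathbb P^1_{W'}$, and $X'$ is a neighbourhood of it. Patch $\alpha$ with the base point on $\mathbb P^1_{W'}\setminus D'$. We get a class $\beta$ on $\mathbb P^1_{W'}$ that pulls back to $\alpha$ and is trivial along $\infty$.

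By $\mathbb A^1$-invariance, $\beta$ is trivial on $\mathbb P^1_{W'}\setminus 0$. It is therefore trivial along the section $1$, and so on $\mathbb A^1_{W'}$. Since $X'$ maps to $\mathbb A^1_{W'}$, the claim follows.

A class in either kernel becomes trivial after inverting some nonzero $f\in\mathcal O(X)$. For (a), apply the claim with $B=\operatorname{Spec}k$ and $B'=T$.

For (b), take $B=\mathbb A^1$ and $B'=\mathbb A^1\setminus x$. Dividing $f$ by a power of the minimal polynomial of $x$ makes it nonzero on $X_x$ and does not change $X'[1/f]$. Then either $f$ is a unit or the claim applies. ∎

## 4. Proof of Theorem A

Let $\mathcal K$ be a bounded-below complex of abelian sheaves on $\mathrm{Sm}_k$, with cohomology sheaves $\underline H^i(\mathcal K)$. For $T\in\mathrm{Sm}_k$, put $\mathcal K^T=R\underline{\mathrm{Hom}}(\mathbb Z[T],\mathcal K)$. Thus $H^i(U,\mathcal K^T)=H^i(T\times U,\mathcal K)$.

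Let $x\in\mathbb A^1_k$ be a closed point, possibly inseparable, and put $C=\mathbb A^1\setminus x$. Define
$$\Gamma_x\mathcal K=\operatorname{fib}(\mathcal K^{\mathbb A^1}\to\mathcal K^{C}),\qquad\text{so that}\qquad H^i(U,\Gamma_x\mathcal K)=H^i_{x\times U}(\mathbb A^1\times U,\mathcal K).$$

Suppose that $U$ is a germ with closed point $u$. Then $x\times U$ is a finite disjoint union of henselian local schemes $Z_z$, indexed by the points $z$ of $x\times u$. Put $X_z=(\mathbb A^1_U)^h_z$. Lemma 3.3, applied to the minimal polynomial of $x$, shows that $X_z$ is a neighbourhood of $Z_z$. So the stalk of $\underline H^i(\Gamma_x\mathcal K)$ at $U$ is
$$H^i(U,\Gamma_x\mathcal K)=\bigoplus_z H^i_{Z_z}(X_z,\mathcal K).\tag{1}$$

**Lemma 4.1.** *Let $M$ be a strongly invariant abelian sheaf. Then $\underline H^0(\Gamma_xM)=0$, and the sheaf $M_x:=\underline H^1(\Gamma_xM)$ is strongly invariant.*

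*Proof.* Let $K$ be the function field of a germ. Then $H^1(\mathbb A^1_K,M)=0$. By excision, $H^2_{x_K}(\mathbb A^1_K,M)$ is a sum of first cohomology groups of fields, so it also vanishes. Hence $H^1(C_K,M)=0$.

Proposition 3.5(a), applied to $BM$, now gives $\underline H^1(M^C)=0$. Therefore the sheaf $M'=\underline H^0(M^C)$ satisfies
$$H^i(U,M')=H^i(C\times U,M)\qquad(i=0,1).$$
So $M'$ is strongly invariant.

Since $\underline H^0(M^{\mathbb A^1})=M$ and $\underline H^1(M^{\mathbb A^1})=0$, there is an exact sequence
$$0\to\underline H^0(\Gamma_xM)\to M\to M'\to M_x\to0 .$$
The curve $C$ contains one of the points $0,1$, and evaluation there splits $M\to M'$. Thus the first term vanishes and $M_x$ is a direct summand of $M'$. ∎

**Lemma 4.2.** *Let $n\ge2$, and suppose that $H^i(-,M)$ is $\mathbb A^1$-invariant for all $i<n$. Then, naturally in $U\in\mathrm{Sm}_k$,*
$$H^n(U,\Gamma_xM)\cong H^{n-1}(U,M_x).$$

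*Proof.* Let $2\le i\le n$. As $X_z$ is henselian,
$$H^i_{Z_z}(X_z,M)=H^{i-1}(X_z\setminus Z_z,M).$$
Since $i-1<n$, the sheaf $K(M,i-1)$ is a motivic space. By Proposition 3.5(b), the group on the right injects into $H^{i-1}$ of the function field, which is zero.

By (1), we get $\underline H^i(\Gamma_xM)=0$ for $2\le i\le n$. Together with Lemma 4.1, this gives $\tau_{\le n}\Gamma_xM\simeq M_x[-1]$. The assertion follows. ∎

**Proof of Theorem A.** We prove the following statement by induction on $n$.

> For every field and every strongly invariant abelian sheaf $M$ over it, $H^i(-,M)$ is $\mathbb A^1$-invariant for $i\le n$.

The case $n=1$ is the definition. Let $n\geq2$, and assume the statement for $n-1$.

The zero section gives a splitting $M^{\mathbb A^1}=M\oplus\mathcal K$. By induction, $\underline H^i(\mathcal K)=0$ for $i<n$. Hence the presheaf
$$R(U)=H^n(U,\mathcal K)=H^n(\mathbb A^1\times U,M)/H^n(U,M)$$
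equals the sheaf $\underline H^n(\mathcal K)$. It suffices to prove that $R(X)=0$ for every germ $X$. We do this by a second induction, on $d=\dim X$, again for all ground fields at once.

If $d=0$, then $\mathbb A^1_X$ has dimension $1<n$, so $R(X)=0$.

Let $d>0$. By Lemma 3.2, after a separable change of ground field we may assume that $X=(\mathbb A^d_k)^h_z$ with $z$ closed. Let $x\in\mathbb A^1$ and $u\in\mathbb A^{d-1}$ be the projections of $z$, and let $U$ be the germ at $u$. Then $X=X_z$ in the notation of (1).

By Lemma 4.2, $H^n(-,\Gamma_xM)\cong H^{n-1}(-,M_x)$. The sheaf $M_x$ is strongly invariant by Lemma 4.1. So the induction on $n$ shows that this presheaf is $\mathbb A^1$-invariant. Since
$$(\Gamma_xM)^{\mathbb A^1}=\Gamma_x(M^{\mathbb A^1})=\Gamma_xM\oplus\Gamma_x\mathcal K,$$
we obtain $H^n(U,\Gamma_x\mathcal K)=0$. By (1), $H^n_{Z_z}(X,\mathcal K)=0$. Hence
$$R(X)\longrightarrow R(X\setminus Z_z)\quad\text{is injective.}\tag{2}$$

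Any $r\in R(X)$ is defined on a smooth scheme $Y$ with $Y^h_z=X$. The germs of $Y$ at the points of $\operatorname{Spec}\mathcal O_{Y,z}\setminus z$ have dimension less than $d$. By the induction on $d$, the section $r$ vanishes on all of them. As $R$ is a sheaf, $r$ vanishes on $\operatorname{Spec}\mathcal O_{Y,z}\setminus z$, and therefore on $X\setminus Z_z$. By (2), $r=0$. ∎

## 5. Proof of Theorem B

We prove a stronger statement, in which $G$ need not be $\mathbb A^1$-invariant.

**Theorem 5.1.** *Let $1\to N\to G\to Q\to1$ be an exact sequence of sheaves of groups. Suppose that $Q$ is $\mathbb A^1$-invariant, and that $G$-torsors on $\mathbb A^1_W$ are trivial for every germ $W$. Then $Q$ is strongly invariant.*

*Proof.* Apply Proposition 3.5(a) to $\mathcal F=Q$. It shows that sections of $Q$ over essentially smooth schemes are determined by their values at generic points. The same follows for sections of $Q$-torsors. We call this *uniqueness*.

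**Step 1.** *If $X$ is a germ of dimension at least $2$ with closed point $z$, then every $q\in Q(X\setminus z)$ extends to $X$.*

The section $q$ lifts to $G$ at the generic point. So it lifts to some $g\in G(X[1/f])$, with $f$ a nonzero non-unit. By Lemmas 3.3 and 3.4, we may view $X$ as a neighbourhood of $D=V(f)$ in $\mathbb A^1_W$.

Patch the trivial $G$-torsors on $X$ and on $\mathbb A^1_W\setminus D$ using $g$. The result is trivial by hypothesis. Thus
$$g=g_1g_2,\qquad g_1\in G(X),\quad g_2\in G(\mathbb A^1_W\setminus D).$$
Let bars denote images in $Q$. The sections $\bar g_1^{-1}q$ and $\bar g_2$ patch to a section $q'\in Q(\mathbb A^1_W\setminus z)$.

One of the sections $0,1$ of $\mathbb A^1_W$ avoids $z$. Let $q_0\in Q(W)$ be the value of $q'$ along it. Since $\dim W\ge1$, the generic fibre of $\mathbb A^1_W\to W$ also avoids $z$. On that fibre, $q'=q_0$ by $\mathbb A^1$-invariance. By uniqueness, $q'=q_0$ everywhere. So $\bar g_1q_0\in Q(X)$ extends $q$.

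**Step 2.** *Let $T$ be a $Q$-torsor on a connected $Y\in\mathrm{Sm}_k$. Let $\sigma$ be a generic section that extends over $Y^h_y$ for every $y$ of codimension one. Then $\sigma$ extends over $Y$.*

By uniqueness, local extensions of $\sigma$ agree on overlaps. So it suffices to extend $\sigma$ over every germ $Y^h_y$. We use induction on the codimension of $y$, which we may assume is at least $2$.

By induction, $\sigma$ extends over $\operatorname{Spec}\mathcal O_{Y,y}\setminus y$, hence over $Y^h_y\setminus y$. The torsor $T$ is trivial on $Y^h_y$, so Step 1 applies.

**Step 3.** *If $y\in Y\in\mathrm{Sm}_k$ has codimension one, then every $N$-torsor on $V=\operatorname{Spec}\mathcal O_{Y,y}$ is trivial.*

As in the proof of Lemma 3.2, $V$ is a local scheme of a smooth curve over a purely transcendental extension $F/k$. By Lemma 3.1, it is a neighbourhood of a closed point of $\mathbb A^1_F$. The torsor is generically trivial, so it extends to $\mathbb A^1_F$ by patching.

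Now consider the exact sequence
$$G(\mathbb A^1_F)\to Q(\mathbb A^1_F)\to H^1(\mathbb A^1_F,N)\to H^1(\mathbb A^1_F,G)=* .$$
The first map is onto, because $Q(\mathbb A^1_F)=Q(F)$ and $G(F)\to Q(F)$ is onto. Hence $H^1(\mathbb A^1_F,N)=*$.

**Step 4.** *If $W$ is a germ of dimension at most $1$, then every $Q$-torsor $T$ on $\mathbb A^1_W$ is trivial.*

It suffices to lift $T$ to a $G$-torsor. Lifts can be patched. Where $T$ is trivialized, lifts are the same as $N$-torsors. In particular, over a henselian local scheme or a field there is exactly one lift up to isomorphism.

Let $U$ be a maximal open subset of $\mathbb A^1_W$ over which $T$ has a lift $P$. It is nonempty.

Suppose that a point $y$ of codimension one lies outside $U$. Choose a lift over the henselization at $y$. Over the fraction field it is isomorphic to $P$. Spreading out and patching extends $P$ to an open set containing $U$ and $y$. This contradicts maximality.

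So the complement of $U$ has codimension at least two. If it is nonempty, then $\dim W=1$ and it is a finite set of closed points of the closed fibre $\mathbb A^1_w$. Let $z$ be one of them, and put $X=(\mathbb A^1_W)^h_z$. Trivialize $T$ on $X$, so that $P|_{X\setminus z}$ becomes an $N$-torsor.

The local scheme of $X$ at the generic point of $X_w$ is a limit of schemes as in Step 3. So this $N$-torsor is trivial there. It is therefore trivial on $X[1/f]$ for some non-unit $f$ that is nonzero on $X_w$.

By Lemma 3.3, $D=V(f)$ is closed in $\mathbb A^1_W$ and $X$ is a neighbourhood of it. Since $D$ meets the closed fibre only in $z$, it lies in the open set $U\cup\{z\}$. Patch $P|_{U\setminus D}$ with the trivial lift on $X$. This gives a lift over $U\cup\{z\}$, again contradicting maximality. Hence $U=\mathbb A^1_W$.

**Step 5.** *Conclusion.*

Let $Y\in\mathrm{Sm}_k$ be connected with generic point $\eta$, and let $T$ be a $Q$-torsor on $\mathbb A^1_Y$. Suppose first that $T$ has a section $\sigma_0$ along the zero section.

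Let $y\in Y$ have codimension at most one. By Step 4 and the $\mathbb A^1$-invariance of $Q$, there is a unique section $\sigma_y$ over $\mathbb A^1\times Y^h_y$ that extends $\sigma_0$. The same reasoning over the function field of $Y^h_y$ shows that $\sigma_y$ extends $\sigma_\eta$.

Every germ of $\mathbb A^1_Y$ at a point of codimension one maps to one of the schemes $\mathbb A^1\times Y^h_y$. By Step 2, $\sigma_\eta$ extends to $\mathbb A^1_Y$. So $T$ is trivial.

In general, $\sigma_0$ exists locally on $Y$. So the direct image of $T$ under $\mathbb A^1_Y\to Y$ is a $Q$-torsor, and $T$ is its pullback. Thus $H^1(Y,Q)\to H^1(\mathbb A^1_Y,Q)$ is surjective. The zero section shows that it is injective. ∎

Combining Theorem B with (F2) gives the following.

**Corollary 5.2.** *Kernels and images of homomorphisms between strongly invariant sheaves of groups are strongly invariant. So is the quotient of a strongly invariant sheaf by a strongly invariant normal subsheaf.*

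## 6. Proof of Theorem C

Write $\pi_n=\pi_n^{\mathbb A^1}(\mathcal X)$ and $H_n=H_n^{\mathbb A^1}(\mathcal X)$.

**Part 1.** The first assertion follows from (F3) and Theorem A. For the second, $\tau_{\le1}\mathcal X=B\pi_1$ is a motivic space. Now apply (F2) inductively to the fibre sequences
$$K(\pi_n,n)\to\tau_{\le n}\mathcal X\to\tau_{\le n-1}\mathcal X.$$

**The universal property.** We recall Morel's argument [Mo12, 6.35]. Suppose that $\mathcal X$ is $(n-1)$-connected with $n\ge1$, and let $\widetilde C$ be its reduced chain complex. By the classical Hurewicz theorem on stalks, $\widetilde C$ is $(n-1)$-connected with $n$-th homology sheaf $\pi_n^{\rm ab}$.

By definition, $H_n$ is the $n$-th homology sheaf of the $\mathbb A^1$-localization $L\widetilde C$. By (F4), $L\widetilde C$ is $(n-1)$-connected and $H_n$ is strictly invariant. So for every strictly invariant $A$,
$$\operatorname{Hom}(H_n,A)=\operatorname{Hom}(L\widetilde C,A[n])=\operatorname{Hom}(\widetilde C,A[n])=\operatorname{Hom}(\pi_n,A).$$
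Thus the Hurewicz map $h:\pi_n\to H_n$ is the universal map to a strictly invariant sheaf.

**Part 2.** For $n\ge2$, the sheaf $\pi_n$ is itself strictly invariant. So $h$ is an isomorphism.

**Part 3.** By Theorems B and A, every $\mathbb A^1$-invariant abelian quotient of $\pi_1$ is strictly invariant. Hence every such quotient map factors through $h$.

Apply this to the image $I$ of $h$. We obtain a map $H_1\to I$ under $\pi_1$. Its composite with the inclusion $I\subset H_1$ is the identity, by universality. So $I=H_1$, and this is the largest such quotient. ∎

## 7. Proof of Theorem D

The idea is that a reciprocity law forces the residues of a strongly invariant sheaf to be closed under norms. Residues of commutators need not be.

### 7.1 First reductions

We check that $X$ is $\mathbb A^1$-connected. For any field $K\supset k$, the fibres of the blow-up over $K$-points are points or copies of $\mathbb P^1_K$. Any two distinct $K$-points of $\mathbb P^2\times\mathbb P^1$ are joined by a nonconstant map from $\mathbb P^1_K$. Its image cannot lie in the centre, whose components have genus one, so it lifts to $X$.

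Thus any two points of the nonempty set $X(K)$ are joined by a chain of projective lines. This implies $\mathbb A^1$-connectedness [AM, Proposition 2.2.7].

If $\pi_1^{\mathbb A^1}(X)^{\rm ab}$ were $\mathbb A^1$-invariant, it would remain so over the separable closure. So for the rest of this section we assume that **$k$ is separably closed**.

### 7.2 Two lemmas on Galois cohomology

Fix an odd prime $\ell$ invertible in $k$, and an isomorphism $\mu_\ell\cong\mathbb Z/\ell$. For a field $K\supset k$, write $H^r(K)$ for Galois cohomology with coefficients $\mathbb Z/\ell$. Write $(f)\in H^1(K)$ for the class of $f\in K^\times$. We use the standard residue maps $\partial$, their compatibility with corestriction, and the reciprocity law on $\mathbb P^1$ [Ro, §§1–2].

Let $\mathcal H^r$ be the Nisnevich sheaf associated with $H^r_{\text{ét}}(-,\mathbb Z/\ell)$. Its value on a field $K$ is $H^r(K)$.

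For $v\in H^1_{\text{ét}}(E,\mathbb Z/\ell)$ and $P\in E(K)$, put $v(P)=P^*v$. The class $v$ comes from the covering $\ell:E\to E$ through a linear form on $E[\ell]$. So $P\mapsto v(P)$ is a component of the Kummer map. In particular it is additive, and it turns traces for finite separable extensions into corestrictions.

Put $L=k(E\times E)$, and let $P_1,P_2\in E(L)$ be the two projections. Let $F\subset L$ be the fixed field of the involution $\iota=(-1,-1)$. Let $s$ be a variable.

**Lemma 7.1.**

(a) *There are $u,u'\in H^1_{\text{ét}}(E,\mathbb Z/\ell)$ such that $\gamma=u(P_1)u'(P_2)$ satisfies $\operatorname{cor}_{L/F}\gamma\ne0$.*

(b) *If $K/F(s)$ is finite, then $\operatorname{cor}_{K/F(s)}v(P)=0$ for all $v$ and all $P\in E(K)$.*

*Proof.* (a) The group $H^2_{\text{ét}}(E\times E,\mathbb Z/\ell)$ has dimension $6$. It is spanned by the two fibre classes and the products $u\times u'$.

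The kernel of its map to $H^2(L)$ is $\operatorname{Pic}(E\times E)/\ell$. This follows from the Kummer sequence and the injectivity of $\operatorname{Br}(E\times E)\to\operatorname{Br}(L)$. The kernel contains the fibre classes, and its dimension is $2+\operatorname{rank}\operatorname{End}(E)\le4$, since $E$ is not supersingular. So $\gamma\ne0$ for some $u,u'$.

The involution $\iota$ changes the sign of both factors of $\gamma$. Hence $\operatorname{res}\operatorname{cor}\gamma=2\gamma\neq0$.

(b) We have $E(L)=E(k)\oplus\operatorname{Hom}(E\times E,E)$, and $\iota$ acts by $-1$ on the torsion-free second summand. So $E(F(s))=E(F)=E(k)$, which is $\ell$-divisible. If $K/F(s)$ is separable, then $\operatorname{cor}v(P)=v(\operatorname{Tr}P)=0$.

In general, let $K_0$ be the maximal separable subextension and put $q=[K:K_0]$. Then $qP\in E(K_0)$, because multiplication by $q$ factors through the $q$-power Frobenius. Hence
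$$q\operatorname{cor}_{K/F(s)}v(P)=q\operatorname{cor}_{K_0/F(s)}v(qP)=0.$$
Since $q$ is prime to $\ell$, the claim follows. ∎

Fix $u,u',\gamma$ as in (a).

**Lemma 7.2.** *Let $I\subset\mathcal H^r$ be a subsheaf of groups. Let $L'/F'$ be a finite separable extension of essentially smooth fields, and let $\delta\in H^{r-1}(L')$ have nonzero corestriction to $F'$. Suppose that:*

(i) *the residue $\partial_\infty$ vanishes on $I(F'(t))$;*

(ii) *$(f)\delta\in I(K)$ for every essentially smooth field $K\supset L'$ and every $f\in K^\times$.*

*Then $I$ is not strongly invariant.*

*Proof.* Choose a closed point $x\in\mathbb A^1_{F'}$ with residue field $L'$. Its henselian local ring $\mathcal O$ contains $L'$. Let $\varpi$ be a uniformizer and $K$ the fraction field.

If $I$ were strongly invariant, then $H^1(\mathbb A^1_{F'},I)=0$. By patching, the map
$$I(\mathcal O)\oplus I(\mathbb A^1_{F'}\setminus x)\to I(K)$$
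would be onto. Applying this to $(\varpi)\delta$ gives $c\in I(\mathbb A^1_{F'}\setminus x)$ with $\partial_xc=\delta$.

All other residues of $c$ on $\mathbb P^1_{F'}$ vanish, the one at infinity by (i). Reciprocity then gives $\operatorname{cor}\delta=0$, a contradiction. ∎

### 7.3 A Heisenberg torsor on $X$

Let $k_0\subset k$ be the algebraic closure of the prime field. Over the perfect field $k_0$, every $\mathbb A^1$-invariant sheaf with transfers is strictly invariant [MVW, Theorem 24.1]. This applies to $\mathcal H^r$. It also applies to the subsheaf with transfers $A\subset\mathcal H^2$ generated by the sections
$$(t)\,v\in\mathcal H^2(\mathbb G_m\times E),\qquad v\in H^1_{\text{ét}}(E,\mathbb Z/\ell).$$
Extending scalars gives strictly invariant sheaves $A$ and $\mathcal H^r$ over $k$.

For a field $K$, the group $A(K)$ is generated by the classes $\operatorname{cor}_{K'/K}\big((f)v(P)\big)$, where $K'/K$ is finite, $f\in K'^\times$ and $P\in E(K')$. Take $K=F(s)(t)$. The residue of such a class at $t=\infty$ is
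$$\sum_{w\mid\infty}w(f)\operatorname{cor}_{\kappa(w)/F(s)}v(P_w),$$
where $P_w$ is the specialization of $P$ at $w$. By Lemma 7.1(b),
$$\partial_\infty A\big(F(s)(t)\big)=0.\tag{3}$$

Let $D_0,D_\infty\subset X$ be the two exceptional divisors. They are disjoint $\mathbb P^1$-bundles over $E$. Choose a Nisnevich cover $\{V_i\}$ of $X$ with equations $f_i$ for $D_0$, and with maps $r_i:V_i\to E$ that extend the projection $D_0\to E$. Such maps exist on germs, by Hensel's lemma and the smoothness of $E$. Put
$$\alpha_i=(f_i)\,r_i^*u\in A(V_i\setminus D_0).$$

Consider a germ of $V_i\times_XV_j$ at a point over $D_0$. The classes $r_i^*u$ and $r_j^*u$ agree at its closed point, hence on the whole germ. So there
$$\alpha_i-\alpha_j=(f_i/f_j)\,r_i^*u.\tag{4}$$
Thus the differences $\alpha_i-\alpha_j$ extend uniquely across $D_0$ and form a cocycle. Let $a\in H^1(X,A)$ be its class. It vanishes on $X\setminus D_0$. Define $b\in H^1(X,A)$ in the same way from $D_\infty$ and $u'$.

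Give $G=A\times A\times\mathcal H^4$ the group law
$$(\alpha,\beta,c)(\alpha',\beta',c')=(\alpha+\alpha',\ \beta+\beta',\ c+c'+\alpha\beta').$$
This is a central extension of $A^2$ by $\mathcal H^4$, so it is strongly invariant by (F2).

The sheaf $\mathcal H^4$ vanishes on the small site of $X$, because affine threefolds over $k$ have $\ell$-cohomological dimension at most $3$. Hence $H^2(X,\mathcal H^4)=0$, and $(a,b)$ lifts to a $G$-torsor. Since $BG$ is a motivic space, this torsor gives a homomorphism
$$\rho:\pi=\pi_1^{\mathbb A^1}(X)\to G.$$
Let $J\subset A^2$ be the image of $\pi$.

**Lemma 7.3.** *Let $K$ be an essentially smooth field, $f\in K^\times$ and $P\in E(K)$. Then $\big((f)u(P),0\big)$ and $\big(0,(f)u'(P)\big)$ lie in $J(K)$.*

*Proof.* By Corollary 5.2, $A^2/J$ is strongly invariant. Since $X$ is $\mathbb A^1$-connected, $H^1(X,A^2/J)=\operatorname{Hom}(\pi,A^2/J)$. So the image of $(a,b)$ in this group is zero.

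Let $\Lambda\cong\mathbb P^1_K$ be the fibre of $D_0$ over $P$. Then $b|_\Lambda=0$, and $\mathcal O(D_0)|_\Lambda=\mathcal O(-1)$. Over $K$, define a homomorphism
$$\chi:\mathbb G_m\to A^2/J,\qquad f\mapsto\big((f)u(P),0\big).$$
By (4), the image of $(a,b)|_\Lambda$ is $\pm\chi_*[\mathcal O(1)]$. This class therefore vanishes.

So the cocycle $\chi(t)$ on $\mathbb G_{m,K}$ is a difference of sections over the two standard affine lines in $\mathbb P^1_K$. These sections are constant. Hence $\chi(t)$ is constant, and it equals $\chi(1)=0$. Thus $\chi=0$, which is the first claim. The second is symmetric. ∎

### 7.4 End of the proof

Let $I=\rho([\pi,\pi])\subset\mathcal H^4$. For a field $K$, the group $I(K)$ is generated by the classes
$$\alpha\beta'-\alpha'\beta,\qquad(\alpha,\beta),(\alpha',\beta')\in J(K).$$
We apply Lemma 7.2 with $F'=F(s)$, $L'=L(s)$ and
$$\delta=u(P_1)\,(s)\,u'(P_2)=-(s)\gamma.$$

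* The class $\operatorname{cor}\delta=-(s)\operatorname{cor}\gamma$ is nonzero, as its residue at $s=0$ shows.
* Condition (i) follows from (3), because classes with zero residue form a subring.
* Condition (ii) follows from Lemma 7.3, because $(f)\delta=\big((f)u(P_1)\big)\cdot\big((s)u'(P_2)\big)$.

So $I$ is not strongly invariant.

Suppose that $\pi^{\rm ab}$ were $\mathbb A^1$-invariant. Then $[\pi,\pi]$ would be strongly invariant by (F2), and so would its image $I$, by Corollary 5.2. This is a contradiction.

Finally, a sheaf that is not $\mathbb A^1$-invariant cannot embed in $H_1^{\mathbb A^1}(X)$. This proves Theorem D. ∎

## 8. Proof of Theorem E

Let $i:\operatorname{Spec}\kappa\to S$ be a closed point with uniformizer $\varpi$. Choose $E$ over $\kappa$ as in Theorem D, and put $Y_0=\mathbb G_m\times E\times E$.

**A sheaf over $\kappa$.** Let $M=H_0^{\mathbb A^1}(Y_0)$, which is strictly invariant. Let $I\subset M$ be the image of the free abelian sheaf $\mathbb Z[Y_0]$. Then $I$ is $\mathbb A^1$-invariant. We claim that it is not strongly invariant.

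Over the separable closure of $\kappa$, the formula
$$(f,P,P')\mapsto(f)\,u(P)\,u'(P')$$
defines a map $\mathbb Z[Y_0]\to\mathcal H^3$. This map factors through $M$, so its image $I'$ is a quotient of $I$. By Lemma 7.1(b), $I'(F(t))=0$. Lemma 7.2, applied to $L/F$ and $\delta=\gamma$, shows that $I'$ is not strongly invariant. By Theorem B, neither is $I$.

**A sheaf over $S$.** Over the function field of $S$, let $T$ be the elliptic curve $y^2+xy=x^3+\varpi$. It has split reduction of type $I_1$ at the chosen point. Let $\widetilde E$ be an elliptic curve with good reduction $E$ there. The Néron model $\mathcal Y$ of $T\times\widetilde E\times\widetilde E$ over $S$ then has fibre $Y_0$ over $\kappa$ [BLR].

For $U\in\mathrm{Sm}_S$ with connected components $U_j$, put
$$\mathcal P(U)=\bigoplus_j\mathbb Z[\mathcal Y(U_j)].$$
By the Néron property and Weil's extension theorem, $\mathcal Y(U_j)$ depends only on the function field of $U_j$. So $\mathcal P$ turns dense open immersions into isomorphisms. It therefore sends Nisnevich distinguished squares to homotopy cartesian squares of complexes. Hence $\mathcal P$ is a sheaf with no higher cohomology, and it is the free abelian sheaf on $\mathcal Y$.

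Abelian varieties contain no rational curves, so $\mathcal P$ is $\mathbb A^1$-invariant. Thus $\mathcal P$ is strictly invariant.

**Failure of Theorem B.** Reduction gives a map $\mathcal P\to i_*M$. Its image is $i_*I$, by Hensel's lemma and the smoothness of $\mathcal Y$. The functor $i_*$ is exact, and $H^n(U,i_*I)=H^n(U_\kappa,I)$. Every smooth $\kappa$-scheme lifts to $S$ Zariski locally. So $i_*I$ is an $\mathbb A^1$-invariant quotient of $\mathcal P$ that is not strongly invariant.

**Failure of Theorem A.** Let $N=\ker(\mathcal P\to i_*M)$. Write $\widetilde H^n(U,-)=H^n(\mathbb A^1\times U,-)/H^n(U,-)$. Since $\mathcal P$ is strictly invariant,
$$\widetilde H^0(U,N)=0,\qquad\widetilde H^{n+1}(U,N)\cong\widetilde H^n(U,i_*I).$$
So $\widetilde H^1(-,N)=0$ and $\widetilde H^2(-,N)\ne0$. Thus $N$ is strongly but not strictly invariant.

**Failure of connectivity.** Regard abelian sheaves as sheaves of spectra. The fibre $\Phi$ of $\mathcal P\to i_*M$ is $\mathbb A^1$-local, and its connective cover is $N$. Suppose that the $\mathbb A^1$-localization $LN$ were connective. Then the induced map $LN\to\Phi$ would lift to $N$, making $N$ a retract of $LN$. So $N$ would be strictly invariant, which it is not. ∎
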